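# Twisted Whittaker category on ramified affine flags and the σ-twisted mixed quantum group

Claude

*Autonomous unpublished manuscript*

**Abstract.** R. Yang identified the twisted Whittaker category on the affine flags of a split group with representations of the mixed quantum group. We extend this theorem to ramified groups, so that it holds for the flag variety of every affine Kac–Moody group. The mixed quantum group is replaced by a Drinfeld double twisted by a diagram automorphism. The quantum parameter and the monodromy along the Iwahori torus are arbitrary, and the coefficients may be any commutative ring. There is also an étale version.

## 1. Introduction

### 1.1. Reminder on work of [AB] and [Y]

Arkhipov and Bezrukavnikov [AB] describe Whittaker sheaves on the affine flag variety $\mathrm{Fl}_G$ as quasi-coherent sheaves on $\check{\mathfrak n}/\check B$. The first category can be twisted by a level. The second deforms to Gaitsgory's category $\mathrm{Rep}^{\rm mxd}_q(\check G)$ [G1], in which Lusztig's form of $U_q(\check{\mathfrak n})$ acts together with its graded dual. Yang [Y] proved that
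$$\mathrm{Whit}_q(\mathrm{Fl}_G)\simeq \mathrm{Rep}^{\rm mxd}_q(\check G)\tag{1.1}$$
for D-modules, provided that $q$ avoids small torsion.

This concerns split groups, that is, untwisted affine Dynkin diagrams. A diagram automorphism $\sigma$ of order $e$ defines a ramified group, with loop group $G(\mathbb C(\!(t^{1/e})\!))^\sigma$ and affine flag variety $\mathrm{Fl}_{G,\sigma}$ [PR]. These give the remaining diagrams $A_N^{(2)},D_N^{(2)},E_6^{(2)},D_4^{(3)}$.

**Question 1.** What replaces the right-hand side of (1.1) for $\mathrm{Fl}_{G,\sigma}$?

At $q=1$ one expects $\check B$ modulo $\sigma$-twisted conjugation. To quantize this, we keep both halves of the mixed quantum group and change the cross relation to
$$[E_i,F_j]=\delta_{i,j}L_i-\delta_{\sigma i,j}K_i .$$

**Question 2.** Does (1.1) hold with this relation, for all $q$ and all coefficient rings?

### 1.2. Main theorem of this paper

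The answer is yes (Theorem 3.3). Let $G$ be almost simple and simply connected, and let $\sigma$ be any diagram automorphism. For every commutative ring $\mathsf e$, every $v\in\mathsf e^\times$ and every monodromy $z$ along the Iwahori torus, there is a t-exact equivalence of highest weight categories
$$\mathrm{Whit}_{v,z}(\mathrm{Fl}_{G,\sigma})\simeq\mathrm{Rep}^{\rm mxd}_{v,z}(\check G,\sigma).$$
Here $q=v^2$. Odd unitary groups, small roots of unity and bad characteristics are all allowed. For $\sigma=1$ we recover (1.1) without its hypothesis (Remark 3.4).

### 1.3. Relation with other work

The closest earlier results are for split groups.

- Losev [Lo] compares integral blocks of the mixed quantum group at odd complex roots of unity with affine Hecke categories; see also Situ [Si].
- Dhillon and Taylor [DT] treat $q=1$ with universal monodromy and integral coefficients.
- Chen and Fu (see [Fu]) and Campbell, Dhillon and Raskin [CDR] relate the two sides of (1.1) to affine Lie algebras.
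- Travkin and Yang [TY] extend (1.1) to supergroups.

We know of no earlier quantum statement of this kind for $\sigma\ne1$.

### 1.4. Strategy of proof

We do not use factorization modules. We treat $v$ and $z$ as variables and show that a highest weight category with a sufficiently faithful fiber functor is determined in codimension one. This follows the idea of Fiebig's moment graph description of Verma flags [Fi] and of Losev's Rouquier–Soergel theory [Lo].

On the geometric side the fiber functor is an affine Whittaker integral, as in [HNY] and [DLYZ]. On the quantum side it is a twisted version of Sevostyanov's Whittaker coinvariants [Se], which are also used in [Lo].

The main difficulty is the faithfulness of the second functor. We identify singular vectors with $\sigma$-twisted traces on Lusztig's algebra and bound the space of traces using PBW bases. We then construct enough traces by reflection and interpolation, adapting Shapovalov's method [Sh].

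### 1.5. Organization of the paper

Section 2 contains preliminaries, and Section 3 states the theorem. Section 4 gives a criterion for equivalence. Sections 5 and 6 verify it on the two sides, modulo Proposition 6.4, which is proved in Section 7.

### 1.6. Generality of our results

We use constructible complexes with perfect stalks in one of two settings.

1. *Betti.* The ground field is $\mathbb C$, and $\mathsf e$ is any commutative ring.
2. *Étale.* The ground field is algebraically closed of characteristic $p>0$, with $p\nmid e\ell$. The ring $\mathsf e$ is a finite extension of $\mathbb Q_\ell$ containing the $p$-th roots of unity, or its ring of integers $\mathcal O$, or its residue field. We fix a generator of the tame fundamental group of $\mathbb G_m$ and allow all monodromies that define Kummer sheaves.

We do not compare our equivalence with the functor $F^L$ of [Y], and we make no claim about factorization structures.

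### 1.7. Conventions and notations

Categories are DG categories, and $\mathcal Hom$ is the complex of maps. Let $\Lambda=\bigoplus_{i\in\Sigma}\mathbb Z\alpha_i$ be the coroot lattice of $G$, with the $W$-invariant form for which short coroots have square length $2$. Let $\rho$ be the half-sum of the positive coroots. Put $v_i=v^{(\alpha_i,\alpha_i)/2}$.

Fix a set $\Sigma_0$ of representatives of the $\sigma$-orbits in $\Sigma$. We identify $\bar\Lambda=\Lambda/(1-\sigma)\Lambda$ with the span of the $\alpha_i$, $i\in\Sigma_0$. The other $\alpha_j$ span a complement $\Lambda'$ to $\Lambda^\sigma$. Let $h$ be the linear function with $h(\alpha_i)=2$ for all $i$.

## 2. Geometric preparation

### 2.1. Affine coroots

A $\sigma$-orbit $J\subset\Sigma$ is either totally disconnected (*type I*) or the middle pair of nodes in $A_{2n}$ (*type II*). Let $\alpha_J\in\bar\Lambda$ be the class of any $\alpha_j$ with $j\in J$, let $\gamma_J=\sum_{j\in J}\alpha_j$, and let $s_J$ be the longest element of $W_J$. A *root* is a pair $(\alpha,\gamma)=w(\alpha_J,\gamma_J)$ with $w\in W^\sigma$. It has the type of $J$, and it is positive if $h(\alpha)>0$.

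The group $W_{\rm aff}=\bar\Lambda\rtimes W^\sigma$ acts on $\bar\Lambda\otimes\mathbb R$. The mirror of a reflection $r$ has the form $(\gamma,x-\xi)=0$, with $(\alpha,\gamma)$ positive and $\xi\in\frac12\mathbb Z\alpha$. Put $\beta_r(x)=(\gamma,x-\xi)$, and double this function if the root has type II and $(\gamma,\xi)\in\mathbb Z$.

By the list in [Ka, Proposition 6.3], the $\pm\beta_r$ are the real coroots of the affine diagram attached to $(G,\sigma)$. The canonical central element $c$ is the constant function $1$.

Let $\mathbf G$ be a Kac–Moody group with this diagram. We choose its maximal torus $\mathbf T$ so that the simple roots, and also the simple coroots, are part of a basis. Let $\mathfrak a$ be the antidominant alcove at the origin, and let $I=\mathbf TI^0$ be its Iwahori subgroup. Then $\mathrm{Fl}=\mathbf G/I$ is $\mathrm{Fl}_{G,\sigma}$ [PR].

### 2.2. Parameters

A *parameter* is a homomorphism $\theta$ from $\mathsf X=X_*(\mathbf T)+\frac12\mathbb Zc$ to $\mathsf e^\times$. The lattice $\Lambda^\sigma\oplus\frac12\mathbb Zc$ is a direct summand of $\mathsf X$. Put
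$$v=\theta(c/2),\qquad z=\theta|_{\Lambda^\sigma},\qquad f_r=1-\theta(\beta_r).$$

The *universal ring* is $R=\mathbb Z[\mathsf X]$, with the tautological parameter. In the étale setting we use instead the completion of $\mathcal O[\mathsf X]$ at the maximal ideal given by $\theta$. In both cases $R$ is a regular domain; let $\mathsf K$ be its fraction field. We will use the following fact.

**(Ht)** If $\beta_1,\dots,\beta_m\in\mathsf X$ are linearly independent, every prime of $R$ containing all $1-\theta(\beta_j)$ has height at least $m$.

A pair $(\mu,\lambda)$ in $\bar\Lambda$ is an *edge* if $\lambda-\mu=n\alpha$ with $n\geq1$ and $(\alpha,\gamma)$ positive. Its *label* is $f_{\mu\lambda}=f_r$, where $r$ exchanges $-\mu-\rho$ and $-\lambda-\rho$. Explicitly, put
$$\tau_{\mu\lambda}=z(\gamma)\,v^{(\lambda+\mu+2\rho,\gamma)}.\tag{2.1}$$
Then $f_{\mu\lambda}=1-\tau_{\mu\lambda}^2$ if the root has type II and $n$ is even, and $f_{\mu\lambda}=1-\tau_{\mu\lambda}$ otherwise. For other pairs put $f_{\mu\lambda}=1$.

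By (Ht), a prime of height one contains at most one $f_r$. So the edges whose labels it contains are disjoint.

### 2.3. Intertwining functors

Let $D_\theta$ be the category of complexes on $\mathbf G/I^0$ with finite-dimensional support that are right $\mathbf T$-equivariant against the Kummer sheaf of $\theta$. Let $J_{w,!}$ and $J_{w,*}$ be the standard and costandard kernels, and put $\Theta_w=-\star J_{w,!}:D_\theta\to D_{\theta w}$. We usually suppress the change of parameter.

The functor $\Theta_w$ is an equivalence with inverse $-\star J_{w^{-1},*}$. Moreover $\Theta_{w'}\Theta_w\simeq\Theta_{ww'}$ when lengths add. See [LY, Lemmas 3.4 and 3.5]; the proofs work with any coefficients.

For a simple reflection $s$, the functor $\Theta_s$ acts along the fibers of a $\mathbb P^1$-fibration. Its kernel on a fiber is a rank one local system on the complement of the diagonal, shifted by $1$. The monodromy around the diagonal is $\theta(\beta_s)^{\pm1}$. Both $\Theta_s$ and $\Theta_s^{-1}$ commute with restriction to, and extension from, locally closed unions of fibers.

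### 2.4. Exponential integrals

For a complex $\mathcal G$ on $\mathbb A^1$ in the étale setting, let $\Phi(\mathcal G)$ be the compactly supported cohomology of its tensor product with the Artin–Schreier sheaf. In the Betti setting put $\Phi(\mathcal G)=R\Gamma_c(\{\operatorname{Re}x\le a\},\mathcal G)$ for $a\gg0$.

**Lemma 2.1.** *The functor $\Phi$ kills constant complexes and takes additive $!$-convolution to tensor product. If $\mathcal L$ is a Kummer sheaf and $j:\mathbb G_m\to\mathbb A^1$ is the inclusion, then $\Phi(j_!\mathcal L[1])\simeq\mathsf e$.*

*Proof.* In the étale setting these are the standard facts on Artin–Schreier sheaves and Gauss sums.

In the Betti setting, the first claim holds because a closed half-plane has no compactly supported cohomology. For the second, restrict from $\{\operatorname{Re}(x+y)\le2a\}$ to $\{\operatorname{Re}x\le a,\operatorname{Re}y\le a\}$. The complement is fibered in half-open intervals along which the sheaf is constant, so it contributes nothing. For the third, the ray $(-\infty,0)$ contributes $\mathsf e$, and its complement in the punctured half-plane is homeomorphic to a closed half-plane. ∎

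## 3. Statement of the main theorem

### 3.1. Definition of the Whittaker category

Let $U$ be the pro-unipotent radical of the Iwahori subgroup of the alcove $\mathfrak a-\rho$. Let $\chi:U\to\mathbb G_a$ be the sum of the simple root coordinates for the walls through $-\rho$. Choose $\mathbb G_m\subset\mathbf T$ scaling $\chi$ with weight one. We use Gaitsgory's Kirillov model [G2], which does not require an exponential sheaf.

**Definition 3.1.** The category $\mathrm{Whit}_\theta(\mathrm{Fl})$ is the ind-completion of the Verdier quotient $D_\theta^{\ker\chi\rtimes\mathbb G_m}/D_\theta^{U\rtimes\mathbb G_m}$.

When an exponential sheaf exists, Fourier transform identifies this with the category of $(U,\chi)$-equivariant sheaves [G2]. Right convolution descends to the quotient.

### 3.2. Twisted mixed quantum groups

Let $H=\bigoplus H_\nu$ be Lusztig's $\mathbb Z[v^{\pm1}]$-form of $U_v(\check{\mathfrak n})$, generated by the divided powers $E_i^{(n)}$, with its braided coproduct [Lu]. Let $A=\bigoplus A_\nu$ be its graded dual, and let $F_i\in A$ be dual to $E_i$. We write $|x|=\nu$ for $x$ in $H_\nu$ or $A_\nu$.

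The Hopf algebras $H\rtimes\langle K_\kappa\rangle_{\kappa\in\Lambda}$ and $A\rtimes\langle L_\kappa\rangle_{\kappa\in\Lambda}$ are paired, with $\langle E_i,F_j\rangle=-\delta_{i,j}$ and $\langle K_\kappa,L_\eta\rangle=v^{-(\kappa,\eta)}$. Their $\sigma$-twisted double $\mathbf U_\sigma$ (cf. [PS]) is their tensor product, with the commutation rule
$$\sum\langle x_{(1)},a_{(1)}\rangle\,x_{(2)}a_{(2)}=\sum a_{(1)}x_{(1)}\,\langle\sigma x_{(2)},a_{(2)}\rangle .$$
Give $E_i$, $F_i$, $K_\kappa$, $L_\kappa$ the degrees $\alpha_i$, $-\alpha_i$, $(1-\sigma)\kappa$, $0$. Conjugation by $L_\kappa$ is multiplication by $v^{-(\kappa,\deg)}$, and
$$K_\kappa E_jK_\kappa^{-1}=v^{(\kappa,\alpha_j)}E_j,\qquad K_\kappa F_jK_\kappa^{-1}=v^{-(\sigma\kappa,\alpha_j)}F_j,$$
$$[E_i,a]=a(-\cdot E_i)\,L_{\alpha_i}-K_{\alpha_i}\,a(E_{\sigma i}\cdot-)\qquad(a\in A).\tag{3.1}$$

A *weight module* is a $\Lambda$-graded module $M$ over $\mathsf e\otimes\mathbf U_\sigma$ such that on $M_\mu$
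$$L_\kappa=v^{-(\kappa,\mu)}\quad(\kappa\in\Lambda),\qquad K_\kappa=z(\kappa)v^{(\kappa,\mu)}\quad(\kappa\in\Lambda^\sigma).$$
A homogeneous vector is *singular* if it is killed by all $E_i^{(n)}$ with $n\ge1$. For $\lambda\in\bar\Lambda$, the *Verma module* $V_\lambda$ is the weight module freely generated by a singular vector $m_\lambda$ of degree $\lambda$.

**Definition 3.2.** The category $\mathrm{Rep}^{\rm mxd}_{v,z}(\check G,\sigma)$ is the ind-completion of the thick subcategory generated by the $V_\lambda$ in the derived category of weight modules.

### 3.3. Statement of Theorem 3.3

In Section 5.3 we define standard objects $\Delta_\lambda\in\mathrm{Whit}_\theta(\mathrm{Fl})$ for $\lambda\in\bar\Lambda$. As in [Y], each side has the t-structure generated by its standard objects, and the costandard objects are characterized by orthogonality to them.

**Theorem 3.3.** *In either setting of Section 1.6, for every $\sigma$ and every parameter $\theta$, there is an $\mathsf e$-linear equivalence*
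$$\mathrm{Whit}_\theta(\mathrm{Fl}_{G,\sigma})\simeq\mathrm{Rep}^{\rm mxd}_{v,z}(\check G,\sigma)$$
*sending $\Delta_\lambda$ to $V_\lambda$. In particular it is t-exact and preserves costandard objects.*

**Remark 3.4.** Let $\sigma=1$, $z=1$ and $\mathsf e=\mathbb C$. The right-hand side is Gaitsgory's category: by the first part of the proof of Proposition 4.3, both are the ind-completed bounded derived category of modules with a Verma flag.

By Riemann–Hilbert, the left-hand side consists of $(U,\chi)$-equivariant twisted D-modules. Averaging to $(N(\!(t)\!),\chi)$-equivariant D-modules is fully faithful [Ra, Theorem 2.7.1] and matches the generators on relevant orbits. This gives (1.1) for all $q$.

For a reductive group, both sides of (1.1) are direct sums of tensor products of the categories for the simple factors, at various $z$.

## 4. Recognition of highest weight categories

In this section $R$ is the universal ring.

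### 4.1. Framed categories

**Definition 4.1.** Let $\mathcal C$ be an $R$-linear category with compact generators $\Delta_\lambda$, $\lambda\in\bar\Lambda$. Let $\mathbb V$ be an exact $R$-linear functor from compact objects to perfect complexes, with $\mathbb V\Delta_\lambda\simeq R$. Let $\mathcal E$ be the closure of the $\Delta_\lambda$ under extensions. We call $\mathcal C$ *framed* if the following hold.

- **(P1)** The complex $\mathcal Hom(\Delta_\mu,\Delta_\lambda)$ is represented by a bounded complex of finite projective modules in degrees $\ge0$. It is $R$ if $\mu=\lambda$. Otherwise it is torsion, and it is zero unless $h(\mu)<h(\lambda)$.
- **(P2)** For $\mathfrak p$ of height one, $\mathrm{Ext}^1(\Delta_\mu,\Delta_\lambda)_{\mathfrak p}\simeq R_{\mathfrak p}/f_{\mu\lambda}$.
- **(P3)** If $k$ is the residue field of a prime of height $\le2$ and $M\in\mathcal E$, then $H^0(\mathcal Hom(M,\Delta_\lambda)\otimes k)\to\mathrm{Hom}_R(\mathbb VM,k)$ is injective.

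By (P1), a compact object $X$ has a finite functorial filtration with graded pieces $\Delta_\lambda\otimes X^\lambda$, in which larger values of $h$ come first. The functors $X\mapsto X^\lambda$ are exact and jointly conservative. Also, $\mathcal E$ is an ordinary exact category.

**Proposition 4.2.** *For two framed categories there is an equivalence of $R$-linear exact categories $\mathcal E\simeq\mathcal E'$ preserving the $\Delta_\lambda$.*

*Proof.* Over $\mathsf K$ the $\Delta_\lambda$ are orthogonal. So for $M\in\mathcal E$, the module $\mathbb VM$ is a *graded lattice*, meaning an $R$-lattice in a $\bar\Lambda$-graded $\mathsf K$-vector space. We describe $\mathcal E$ in terms of these lattices.

*Step I: morphisms.* Let $M,N\in\mathcal E$, and let $\mathfrak q$ have height $\le2$. By (P1) and (P3), the cone of $\mathcal Hom(M,N)\to\mathrm{Hom}_R(\mathbb VM,\mathbb VN)$ is, over $R_{\mathfrak q}$, a complex $C^\bullet$ of free modules in degrees $\ge0$. Hence for every $R_{\mathfrak q}$-module $Q$ we have an exact sequence
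$$0\to H^0(\mathcal Hom(M,N)\otimes Q)\to\mathrm{Hom}_R(\mathbb VM,\mathbb VN\otimes Q)\to C^0\otimes Q.\tag{4.1}$$
Taking $Q=R_{\mathfrak q}$ and $Q=\mathsf K$, we see that $\mathrm{Hom}(M,N)$ agrees at $\mathfrak q$ with the module of maps of graded lattices. Both modules are reflexive, the first by (P1). So they are equal.

*Step II: extensions.* Suppose that $M^\lambda=0$. Then $\mathcal Hom(M,\Delta_\lambda)=P^\bullet$ is torsion, and we have a map
$$\mathrm{Ext}^1(M,\Delta_\lambda)=H^0(P^\bullet\otimes\mathsf K/R)\to\mathrm{Hom}_R(\mathbb VM,\mathsf K/R).\tag{4.2}$$
It is injective, by (4.1) and the inclusion $\mathsf K/R\subset\bigoplus_{\mathfrak p}\mathsf K/R_{\mathfrak p}$, where $\mathfrak p$ runs over primes of height one.

Let $E$ be the module of maps $\varphi$ in the target whose components $\varphi_{\mathfrak p}$ satisfy the following two conditions.

- If there is an edge $(\mu,\lambda)$ with label in $\mathfrak p$, then $f_{\mu\lambda}\varphi_{\mathfrak p}=0$, and $\varphi_{\mathfrak p}$ kills the vectors with zero $\mu$-component.
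- If there is no such edge, then $\varphi_{\mathfrak p}=0$.

We claim that $E$ is the image of (4.2). At a prime $\mathfrak p$ of height one this follows from (P2). Indeed, since the edges with labels in $\mathfrak p$ are disjoint, the factors $\Delta_\mu$ form a direct summand of $M_{\mathfrak p}$, and no other factor contributes. At primes of height two the claim then follows from (4.1) with $Q=\mathsf K/R_{\mathfrak q}$.

Suppose that $\mathfrak q$ is a minimal prime of the support of $E/\mathrm{Ext}^1$. It has height $\ge3$. For a suitable $f\neq0$ we have $\mathrm{Ext}^1=\ker(P^0/f\to P^1/f)$, which has depth $\ge2$ at $\mathfrak q$. The module $E\subset\mathrm{Hom}(\mathbb VM,R/f)$ has depth $\ge1$. So the quotient has positive depth, a contradiction.

*Step III: objects.* The graded lattice of the extension with class $\varphi$ is the pullback of $\mathsf K\to\mathsf K/R$ along $\pm\varphi$, with $\mathsf K$ in degree $\lambda$. The module $E$ depends only on the graded lattice of $M$.

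Every nonzero object of $\mathcal E$ is an extension of some $M$ with $M^\lambda=0$ by $\Delta_\lambda^{\oplus n}$. By induction, $\mathcal E$ and $\mathcal E'$ give the same graded lattices.

Finally, $M^\lambda$ is the image in the $\lambda$-component of the vectors of $\mathbb VM$ supported in $h\ge h(\lambda)$. Hence the exact sequences also agree. ∎

### 4.2. Passing to derived categories

Let $\mathcal E_{\le n}$ consist of the objects whose factors $\Delta_\lambda$ have $h(\lambda)\le n$. Consider two more conditions.

- **(P4)** Each $M\in\mathcal E_{\le n}$ is an admissible quotient of some $P\in\mathcal E_{\le n}$ with $\mathrm{Ext}^{>0}(P,\mathcal E_{\le n})=0$.
- **(P4′)** For each $P\in\mathcal E$ and each $\lambda$ there is a triangle $\Delta_\lambda\to X\to Y$ of compact objects with $\mathrm{Ext}^{>0}(P,X)=0$. Here each $Y^\nu$ lies in degrees $\le0$, and is zero unless $h(\nu)<h(\lambda)$.

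**Proposition 4.3.** *Let $\mathcal C$ and $\mathcal C'$ be framed, and suppose that they satisfy (P4) and (P4′) respectively. Then there is an $R$-linear equivalence $\mathcal C\simeq\mathcal C'$ preserving the $\Delta_\lambda$.*

*Proof.* Since $\mathcal E$ has no negative Ext groups, there is a realization functor $D^b(\mathcal E)\to\mathcal C$. Under (P4), all positive Ext classes are effaceable in $\mathcal E$. So this functor is fully faithful, and $\mathcal C=\operatorname{Ind}D^b(\mathcal E)$.

It remains to prove (P4) for $\mathcal C'$. Transport $P$ by Proposition 4.2. Then $\mathrm{Ext}^1(P,\Delta_\lambda)=0$ for $h(\lambda)\le n$. We prove that the higher Ext groups vanish by induction on $h(\lambda)$; for very negative $h(\lambda)$ this is (P1). For $m\ge2$, the group $\mathrm{Ext}^m(P,\Delta_\lambda)$ is a quotient of $\mathrm{Ext}^{m-1}(P,Y)$, which is zero by induction. ∎

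## 5. Standard objects of the Whittaker category

### 5.1. Relevant orbits

Put $O_w=UwI/I$. Its dimension $d(w)$ is the number of mirrors separating $\mathfrak a-\rho$ from $w\mathfrak a$.

The character $\chi$ is trivial on the stabilizer of $wI$ exactly when $w\mathfrak a$ lies in the dominant chamber with vertex $-\rho$. Such $w$ are called *relevant*. Let $W_\bullet$ be the stabilizer of $-\rho$. Each coset $W_\bullet w$ contains one translation $t^\lambda$ and one relevant element $\bar w$, and the latter maximizes $d$. Let $w_\circ$ be the relevant element whose alcove has vertex $-\rho$.

**Lemma 5.1.** *On $O_w$, the quotient of Definition 3.1 is $\mathrm{Perf}(\mathsf e)$ if $w$ is relevant, and zero otherwise.*

*Proof.* If $w$ is irrelevant, then $\ker\chi$ acts transitively with connected unipotent stabilizers. So the numerator equals the denominator.

If $w$ is relevant, $\chi$ descends to a map $O_w\to\mathbb A^1$ whose fibers are the orbits of $\ker\chi$. The numerator consists of complexes on $\mathbb A^1$ that are $\mathbb G_m$-equivariant against a Kummer sheaf $\mathcal L$. The denominator consists of the constant ones.

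The global sections of such a complex equal its stalk at $0$. So the quotient is identified with the right orthogonal of the denominator, which consists of the objects $j_!\mathcal L\otimes P$ with $P\in\mathrm{Perf}(\mathsf e)$. ∎

Restriction and extension functors preserve $U$-equivariance, so they descend to the quotients with their adjunctions. For relevant $w$, let $\Delta^{\rm ver}_w$ and $\nabla^{\rm ver}_w$ be the $!$- and $*$-extensions of $\chi^*j_!\mathcal L[d(w)]$.

Each of these two families generates the category. The complex $\mathcal Hom(\Delta^{\rm ver}_x,\nabla^{\rm ver}_y)$ is $\mathsf e$ for $x=y$ and zero otherwise, and $\Delta^{\rm ver}_{w_\circ}=\nabla^{\rm ver}_{w_\circ}$. Extension of scalars preserves both families. Hence the Whittaker category over $\mathsf e$ is the base change of the one over $R$.

### 5.2. The fiber functor

Let $U^-$ be generated by the root subgroups that are negative on $w_\circ\mathfrak a$. It acts freely on the open cell $O=U^-w_\circ I/I$, which trivializes the twisting there. Let $\phi:O\simeq U^-\to\mathbb G_a$ be a character that is nontrivial on every simple root subgroup and agrees with $\chi$ on $U\cap U^-$. Put
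$$\mathbb V(\mathcal F)=\Phi(\phi_!(\mathcal F|_O))[d(w_\circ)-1].$$
If $\mathcal F$ is $U$-equivariant, then $\phi_!(\mathcal F|_O)$ is constant. So $\mathbb V$ descends to the Whittaker category. Since $O_{w_\circ}\simeq U\cap U^-$, Lemma 2.1 gives $\mathbb V\Delta^{\rm ver}_{w_\circ}\simeq\mathsf e$.

**Lemma 5.2.** *For every simple reflection $s$ we have $\mathbb V\circ\Theta_s\simeq\mathbb V$.*

*Proof.* The union of the $s$-lines meeting $O$ is $U^-_1\times\mathbb P^1$, for a subgroup $U_1^-\subset U^-$. In these coordinates $O=U^-_1\times\mathbb A^1$ and $\phi(u,x)=\phi(u)+x$.

The kernel of $\Theta_s$ from $y\in\mathbb P^1$ to $x\in\mathbb A^1$ is constant in $x$ for $y=\infty$. This part is killed by $\Phi$. For $y\neq\infty$ the kernel is a Kummer sheaf $\mathcal L$ in $x-y$. This part gives the additive convolution of $\phi_!(\mathcal F|_O)$ with $j_!\mathcal L[1]$. Now apply Lemma 2.1. ∎

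**Lemma 5.3.** *Let $x$ be relevant. Then $\mathbb V\Delta_x^{\rm ver}\simeq\mathsf e$, and the following hold.*

1. *If $d(xs)>d(x)$, then $xs$ is relevant, $\Theta_s\Delta^{\rm ver}_x\simeq\Delta^{\rm ver}_{xs}$ and $\Theta_s^{-1}\nabla^{\rm ver}_x\simeq\nabla^{\rm ver}_{xs}$. There is a triangle*
$$\Delta^{\rm ver}_{xs}\to\Theta_s^{-1}\Delta^{\rm ver}_x\to\Delta^{\rm ver}_x\otimes\mathrm{Cone}(f_s:\mathsf e\to\mathsf e).$$
2. *If $xs$ is irrelevant, then $\Theta_s^{\pm1}\Delta^{\rm ver}_x\simeq\Delta^{\rm ver}_x$.*

*Proof.* We may work on $O_x\sqcup O_{xs}$. In case (1), this is a $\mathbb P^1$-bundle with section $O_x$. The functors $\Theta_s$ and $\Theta_s^{-1}$ send the generator on $O_x$ to the $!$- and $*$-extension of the generator on $O_{xs}$. The stalk of the latter along $O_x$ is computed by the monodromy $\theta(\beta_s)^{\pm1}$. This proves (1). Lemma 5.2 and induction on $d(x)$ then give $\mathbb V\Delta^{\rm ver}_x\simeq\mathsf e$.

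In case (2), the Whittaker category of the union is $\mathrm{Perf}(\mathsf e)$. So $\Theta_s^{\pm1}\Delta^{\rm ver}_x\simeq\Delta^{\rm ver}_x\otimes P$ for some $P$. Applying $\mathbb V$ gives $P\simeq\mathsf e$. ∎

### 5.3. Standard objects

We use the alcove walk description of Wakimoto sheaves [Gö]. For $y\in W_{\rm aff}$, choose $u$ with $u\mathfrak a$ very deep in the antidominant chamber, and put
$$\Delta(y)=\Theta_{u^{-1}y}\Theta_{u^{-1}w_\circ}^{-1}\Delta^{\rm ver}_{w_\circ},\qquad \Delta_\lambda=\Delta(t^\lambda).$$
Then $\Delta(ys)=\Theta_s^{\pm1}\Delta(y)$, with the sign $+$ exactly when the step from $y\mathfrak a$ to $ys\mathfrak a$ goes in the dominant direction. This recursion shows that $u$ does not matter. It also gives
$$\Delta(y)=\Delta^{\rm ver}_y\quad(y\text{ relevant}),\qquad\Theta_{t^\eta}\Delta_\lambda=\Delta_{\lambda+\eta}\quad(\eta\text{ dominant}).\tag{5.1}$$
Thus one equivalence, commuting with $\mathbb V$, turns any finite set of the $\Delta_\lambda$ into objects $\Delta^{\rm ver}_{t^{\lambda+\eta}}$.

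Counting mirrors with signs gives a constant $d_0$ such that
$$h(\lambda)+d_0\le d(t^\lambda)\le d(\overline{t^\lambda}),\quad\text{with equalities if $t^\lambda$ is relevant.}\tag{5.2}$$

**Lemma 5.4.** *For every $n$, the $\Delta_\lambda$ with $d(\overline{t^\lambda})\le n$ generate the same thick subcategory as the $\Delta^{\rm ver}_x$ with $d(x)\le n$.*

*Proof.* Write $t^\lambda=ux$ with $u\in W_\bullet$ and $x$ relevant. Walk from $w_\circ$ to $uw_\circ$ around the vertex $-\rho$. By Lemma 5.3(2), this does not change $\Delta^{\rm ver}_{w_\circ}$.

Then follow the image under $u$ of a minimal gallery from $w_\circ$ to $x$. By Lemma 5.3(1), the result agrees with $\Delta^{\rm ver}_x$ modulo objects on orbits of smaller dimension. Now use induction on $n$. ∎

### 5.4. Verification of the axioms

**Proposition 5.5.** *Over the universal ring, $\mathrm{Whit}_\theta(\mathrm{Fl})$ is framed and satisfies (P4′).*

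*Proof. Step I: faithfulness.* Let $k$ be the residue field of a maximal ideal. Call an object over $k$ *connective* if it is an iterated extension of objects $\Delta^{\rm ver}_x[n]$ with $n\ge0$. By Lemma 5.3, the functor $\Theta_s^{-1}$ preserves connective objects, and $\mathbb V$ sends them to degrees $\le0$.

We claim that $\mathrm{Hom}(M,\Delta^{\rm ver}_y)\to\mathrm{Hom}(\mathbb VM,k)$ is injective for connective $M$. By Lemmas 5.2 and 5.3, applying functors $\Theta_s^{-1}$ reduces this to $y=w_\circ$. A nonzero map $M\to\nabla^{\rm ver}_{w_\circ}$ has connective fiber. So it is surjective on $H^0\mathbb V$, which proves the claim.

Apply the claim to $M[n]$ with $M\in\mathcal E$ and $n\geq 0$, using (5.1). It follows that both $\mathcal Hom(M,\Delta_\lambda)$ and the cone of its map to $\mathrm{Hom}_R(\mathbb VM,R)$ have Tor-amplitude in degrees $\ge0$. This gives (P3) and the first sentence of (P1). The rest of (P1), except for torsion, follows from (5.1), (5.2) and supports.

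*Step II: codimension one.* Put $\xi_x=x^{-1}(-\rho)$. For relevant $x\ne y$, write $x\xrightarrow{r}y$ if the reflection $r$ exchanges $\xi_x$ and $\xi_y$, and $\xi_x$ is on the same side of its mirror as $\mathfrak a$.

Let $\mathfrak p$ have height one. We claim that $\mathcal Hom(\Delta^{\rm ver}_x,\Delta^{\rm ver}_y)_{\mathfrak p}$ is $(R_{\mathfrak p}/f_r)[-1]$ if $x\xrightarrow{r}y$, and zero if there is no such $r$. We use induction on $d(y)$, for all $W_{\rm aff}$-translates of $\theta$ at once.

If $y=w_\circ$, the complex is zero. There is no such $r$, since $\xi_y$ is in the closure of $\mathfrak a$. Otherwise write $y=y's$ with $y'$ relevant and $d(y')<d(y)$. The complex is then
$$\mathcal Hom(\Theta_s^{-1}\Delta^{\rm ver}_x,\Delta^{\rm ver}_{y'})_{\mathfrak p}.$$
If $x=y'$, Lemma 5.3(1) gives $(R_{\mathfrak p}/f_s)[-1]$, and indeed $x\xrightarrow{s}y$.

Let $x\ne y'$, and put $x'=\overline{xs}$. By Lemma 5.3, the object $\Theta_s^{-1}\Delta^{\rm ver}_x$ differs from $\Delta^{\rm ver}_{x'}$ at most by $\Delta^{\rm ver}_x\otimes\mathrm{Cone}(f_s)$. If this term contributed at $\mathfrak p$, we would have $f_s\in\mathfrak p$, and also $x\xrightarrow{r}y'$ with $f_r\in\mathfrak p$. Then $r=s$ and $x=y$, which is false.

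Finally, $x\xrightarrow{r}y$ is equivalent to $x'\xrightarrow{srs}y'$. Indeed, either relation forces $r\ne s$, and only the mirror of $s$ separates $\mathfrak a$ from $s\mathfrak a$. This proves the claim. With (5.1), it gives (P2) and the torsion property.

*Step III: costandard objects.* We claim that all the complexes $(\nabla^{\rm ver}_x)^\nu$ lie in degrees $\le0$. It suffices to check this over a field $k$ as in Step I. By (5.1), it suffices to show that $\Theta_{t^\eta}\nabla^{\rm ver}_x$ is connective. Writing $x=w_\circ w$, we have
$$\Theta_{t^\eta}\nabla^{\rm ver}_x=\Delta^{\rm ver}_{w_\circ}\star(J_{w,*}\star J_{t^\eta,!}).$$
The kernel in parentheses is the $*$-direct image of a perverse sheaf under an affine morphism, so it lies in perverse degrees $\le0$. This is Mirković's observation; see [AB].

The kernel is therefore an iterated extension of objects $J_{y,!}[n]$ with $n\ge0$. Each $\Delta^{\rm ver}_{w_\circ}\star J_{y,!}$ is some $\Delta^{\rm ver}_{x'}$. To see this, write $y$ as an element of $w_\circ^{-1}W_\bullet w_\circ$ times a minimal coset representative, and use Lemma 5.3. The claim follows.

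For (P4′), we may assume by (5.1) that $t^\lambda$ is relevant, and that so is $t^\mu$ for each factor $\Delta_\mu$ of $P$. Take $X=\nabla^{\rm ver}_{t^\lambda}$. The cone $Y$ lives on orbits of smaller dimension. By Lemma 5.4 and (5.2), it involves only $\nu$ with $h(\nu)<h(\lambda)$. ∎

## 6. Verma modules and twisted traces

From now on $R=\mathbb Z[\mathsf X]$. Conditions (P1)–(P4) are preserved by the flat base change to the universal ring of the étale setting.

### 6.1. Induction and the fiber functor

Put $B=A\rtimes\langle K_\kappa\rangle_{\kappa\in\Lambda'}$. Induction from graded $H$-modules to weight modules is the exact functor $N\mapsto B\otimes N$. So $V_\lambda$ is free of rank one over $B$. Its top part is $\mathcal S_\lambda=\bigoplus_{\kappa\in\Lambda'}R\,K_\kappa m_\lambda$.

The complex $\mathcal Hom(V_\mu,V_\lambda)$ is the degree $\mu$ part of the bar complex computing the $H$-cohomology of $V_\lambda$. It is a finite complex of finite free modules, and it commutes with base change. This gives (P1), except for torsion.

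For $h(\mu)\le n$, take the free $H$-module on a generator of degree $\mu$, and divide by its part in degrees with $h>n$. The induced module has a Verma flag with quotient $V_\mu$. It has no higher Ext groups to $\mathcal E_{\le n}$, because the part we removed has a free resolution in degrees with $h>n$. The horseshoe lemma gives (P4).

Order $\Sigma_0$. For $\nu=\sum_{i\in\Sigma_0}\nu_i\alpha_i$ put $g_\nu=\prod_{i\in\Sigma_0}E_i^{(\nu_i)}$. For $a\in A_\nu$, let $\psi(a)=a(g_\nu)$ if $\nu\in\bar\Lambda$, and $\psi(a)=0$ otherwise. The coproduct formula for divided powers gives
$$\psi(ab)=v^{\varepsilon(|a|,|b|)}\psi(a)\psi(b)$$
for an integral bilinear form $\varepsilon$. Let $\mathbb V(M)$ be the quotient of $\bigoplus_{\mu\in\bar\Lambda}M_\mu$ by the relations
$$am=\psi(a)v^{-\varepsilon(\nu,\eta)}m\qquad(a\in A_\nu,\ m\in M_\eta,\ \eta-\nu\in\bar\Lambda).$$
This functor is right exact. It is exact on Verma flags, since these are free over $A$, and $\mathbb V(V_\lambda)=R$. By (P4), it extends to all compact objects.

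### 6.2. Singular vectors are twisted traces

Extend $z$ to $\Lambda$ by $z(\Lambda')=1$. Given $\mu$ and $\lambda$, put
$$\zeta(\kappa)=z(\kappa)\,v^{(\lambda,\kappa)+(\mu+2\rho,\sigma\kappa)}.$$
For an edge with root $(\alpha,\gamma)$, this gives $\zeta(\gamma)=\tau_{\mu\lambda}$. Let $C_{\mu\lambda}$ be the sum of the $R\otimes H_\nu$ with $\nu\equiv\lambda-\mu \bmod (1-\sigma)\Lambda$, modulo the relations
$$xy\equiv\zeta(|y|)\,\sigma(y)x.\tag{6.1}$$
We refer to (6.1) as *rotating* $y$.

**Lemma 6.1.** *For every $R$-module $Q$ we have $\mathrm{Hom}(V_\mu,V_\lambda\otimes Q)=\mathrm{Hom}_R(C_{\mu\lambda},Q)$. Up to a unit, $\mathbb V$ is evaluation at $g_{\lambda-\mu}$.*

*Proof.* To a vector $m=\sum_\kappa a_\kappa K_\kappa m_\lambda$ of degree $\mu$, attach the functional
$$\hat m=\sum_\kappa v^{(\lambda,\kappa)-(\eta_\kappa,\eta_\kappa)/2}a_\kappa,\qquad\eta_\kappa=\lambda+(1-\sigma)\kappa.$$
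Then
$$\widehat{E_i^{(n)}m}(x)=v^{-n(\mu+n\alpha_i+|x|,\alpha_i)}\sum_{s=0}^n(-1)^sv_i^{s(n-1)}\zeta(\alpha_i)^s\,\hat m\big(E_{\sigma i}^{(s)}xE_i^{(n-s)}\big).$$
For $n=1$ this is (3.1). The general case follows by iteration and the quantum binomial theorem.

Suppose that $\hat m$ respects (6.1) for $y=E_i^{(s)}$ with $s<n$. Since $\sum_s(-1)^sv_i^{s(n-1)}{n\brack s}_i=0$, the sum above becomes
$$\hat m(xE_i^{(n)})-\zeta(\alpha_i)^n\hat m(E_{\sigma i}^{(n)}x).$$
Induction on $n$ proves the first claim. The second follows from the definition of $\mathbb V$. ∎

### 6.3. Relative rank one

Let $J$ be an orbit, let $i\in J$, and let $H_J$ be generated by the $E_j^{(n)}$ with $j\in J$. Let $\zeta$ be a character of $\bigoplus_{j\in J}\mathbb Z\alpha_j$ such that $\tau=\zeta(\gamma_J)$ has the form (2.1).

For $n\ge1$, let $C_n$ be the part of $R\otimes H_J$ of total degree $n$, modulo (6.1). Put $f=1-\tau^2$ if $J$ has type II and $n$ is even, and $f=1-\tau$ otherwise.

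**Lemma 6.2.**

1. *The module $C_n$ is generated by $E_i^{(n)}$ and killed by $1-\tau^n$.*
2. *For $\mathfrak p$ of height one, $(C_n)_{\mathfrak p}\simeq R_{\mathfrak p}/f$.*

*Proof.* (1) Rotating $E_i^{(n)}$ exactly $|J|$ times multiplies it by $\tau^n$. In type I the algebra is commutative, and rotations turn every $E_j$ into $E_i$.

In type II write $J=\{1,2\}$. If $\{j,k\}=J$ and $\nu_k\ge\nu_j$, then $H_\nu$ has the basis $E_j^{(a)}E_k^{(\nu_k)}E_j^{(c)}$ with $a+c=\nu_j$ [Lu, 14.5.4].

Rotation permutes the three exponents of such a monomial cyclically. Bring the smallest exponent $b$ to the middle and expand in this basis. The new outer exponents have sum $b$. So if $b>0$, the smallest exponent decreases. When $b=0$, we have a multiple of $E_1^{(n)}$ or $E_2^{(n)}$, and these are rotations of each other.

(2) We may assume that $1-\tau^n\in\mathfrak p$. Then $R_{\mathfrak p}$ contains $\mathbb Q(v)$. Since $f$ is squarefree, it suffices to prove two things over $\mathbb Q(v)$-algebras: $f$ kills $C_n$, and $C_n\ne0$ over a field in which $f=0$.

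In type I, rotating one letter $|J|$ times gives $(1-\tau)C_n=0$. If $\tau=1$, choose nonzero scalars with $c_j=\zeta(\alpha_j)c_{\sigma j}$. The character $E_j\mapsto c_j$ then respects (6.1).

In type II put $\zeta_j=\zeta(\alpha_j)$ and
$$X=E_1E_2-vE_2E_1,\qquad Y=\sigma(X).$$
For $w\in H_\nu$ let $d=\nu_1-\nu_2$. The Serre relations give $Xw=v^dwX$ and $Yw=v^{-d}wY$. Over $\mathbb Q(v)$, the space $H_\nu$ has a basis of monomials $X^aY^bE_1^d$ if $d\ge0$, and $X^aY^bE_2^{-d}$ if $d\le0$.

By rotating the last letter, we see that the monomials with $|d|\le1$ span $C_n$. If $n$ is even, rotating a factor $X$ or $Y$ twice multiplies such a monomial by $\tau^2$. If $n$ is odd, rotating the letter $E_j$ twice multiplies it by $\tau$. So $fC_n=0$.

Now let $f=0$. On each of the $n+1$ spaces $H_\nu$ of total degree $n$, the functionals respecting (6.1) for $y=X,Y$ form a line. Take $a$ in the sum of these lines. We need the vanishing of
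$$\delta_1(w)=a(wE_1)-\zeta_1a(E_2w),\qquad\delta_2(w)=a(wE_2)-\zeta_2a(E_1w).$$
Fix one of the $n$ possible degrees of $w$. Each $\delta_j(w'X)$ is a unit multiple of $\delta_j(w'Y)$. So each $\delta_j$ vanishes once it vanishes on one basis monomial.

The two resulting conditions are equivalent. For $d>0$ we have $\zeta_2\delta_1(E_1w')+\delta_2(w'E_1)=0$, because $a$ respects (6.1) for $y=E_1E_2$. The case $d<0$ is symmetric. For $d=0$ we have $\tau=1$ and $\delta_1(X^m)+\zeta_1v^m\delta_2(X^m)=0$.

So there are $n$ linear equations in $n+1$ unknowns, and a nonzero solution exists. ∎

### 6.4. Arbitrary rank

**Lemma 6.3.** *Let $\mu\ne\lambda$. Let $\mathfrak q$ be a prime of height $\le1$, or a prime of height two containing $f_r$ for two distinct parallel mirrors. Then $(C_{\mu\lambda})_{\mathfrak q}=0$ unless $(\mu,\lambda)$ is an edge. For an edge with $\lambda-\mu=n\alpha$, it is a quotient of the rank one module $(C_n)_{\mathfrak q}$ of the same type, with $\tau=\tau_{\mu\lambda}$.*

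*Proof.* Choose a reduced expression $s_{J_1}\cdots s_{J_N}$ of the longest element of $W^\sigma$. Let $H^k$ be the image of $H_{J_k}$ under Lusztig's automorphism attached to $s_{J_1}\cdots s_{J_{k-1}}$. These automorphisms commute with $\sigma$, and the $H^k$ correspond to the positive roots $(\alpha^k,\gamma^k)$.

By the integral PBW theorem [Lu], multiplication $H^1\otimes\dots\otimes H^N\to H$ is bijective. Filter $H$ lexicographically by the total degrees of the factors. By the Levendorskii–Soibelman relations [DP], distinct factors commute up to powers of $v$ in the associated graded algebra.

Consider a monomial $x_1\cdots x_N$ in $\operatorname{gr}C_{\mu\lambda}$, with $x_k$ of positive degree. Rotating $x_k$ exactly $e$ times shows that the monomial is killed by some $1-z(\gamma^k)^av^b$ with $a>0$. By (Ht), the prime $\mathfrak q$ contains such an element for at most one $k$. So only monomials with a single nontrivial factor survive, and these span a quotient of $C_n$. ∎

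Over $\mathsf K$, it follows that all singular vectors of $V_\lambda$ lie in $\mathcal S_\lambda$. So the map from $V_\lambda$ to the graded $H$-module coinduced from $\mathcal S_\lambda$ is injective. It is then bijective, by comparing ranks. Hence $\mathcal Hom(V_\mu,V_\lambda)$ is torsion for $\mu\ne\lambda$, which completes (P1).

The lower bound is the following statement, proved in Section 7.

**Proposition 6.4.** *Let $(\mu,\lambda)$ be an edge, and let $\mathfrak p$ be a prime of height one containing $f_{\mu\lambda}$. Over $R/\mathfrak p$ there is a morphism $V_\mu\to V_\lambda$ that induces an isomorphism on $\mathbb V$.*

### 6.5. Proof of Theorem 3.3 modulo Proposition 6.4

We have $\mathrm{Ext}^1(V_\mu,V_\lambda)=\mathrm{Hom}_R(C_{\mu\lambda},\mathsf K/R)$ for $\mu\neq\lambda$. So (P2) follows from Lemmas 6.2 and 6.3 and Proposition 6.4.

For (P3), let $\mathfrak q$ have height $\le2$ and residue field $k$. Since $\mathbb V$ is right exact, it suffices to prove the following over $k$:

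$(*)$ Every nonzero submodule of $V_\lambda$ contains the image of a morphism $V_\mu\to V_\lambda$ on which $\mathbb V$ is nonzero.

Let $W_{\mathfrak q}$ be generated by the $r$ with $f_r\in\mathfrak q$. Every reflection in this group has $f_r\in\mathfrak q$. The group acts on $\bar\Lambda$ through the points $-\lambda-\rho$.

We first show that $\mathrm{Hom}(V_\mu,V_\lambda\otimes k)=0$ unless $\mu\in W_{\mathfrak q}\lambda$. Take $P\to V_\mu$ as in (P4), with $n\ge h(\lambda)$. Consider the idempotent of $P\otimes\mathsf K$ that projects to the factors in the orbit of $\mu$. By (P2), it is regular at every prime of height one in $\mathfrak q$. By reflexivity, it cuts out a summand $P'$ of $P_{\mathfrak q}$, which still surjects onto $V_\mu$. If $\lambda$ is in another orbit, then $\mathcal Hom(P',V_\lambda)$ is both projective and torsion, hence zero. The assertion follows.

*Suppose that $W_{\mathfrak q}$ is finite.* Descend from $\lambda$ along edges with labels in $\mathfrak q$ to the element $\mu$ of its orbit that minimizes $h$. Over $k$, all singular vectors of $V_\mu$ lie in $\mathcal S_\mu$, so $V_\mu$ is simple. Composing the morphisms of Proposition 6.4 gives $V_\mu\to V_\lambda$, nonzero on $\mathbb V$.

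The dual PBW basis gives $A\otimes k$ a filtration whose associated graded algebra is a quantum affine space [DP]. So $B\otimes k$ is a noetherian domain, and any two nonzero submodules of $V_\lambda$ meet. Hence each of them contains $V_\mu$.

*Suppose that $W_{\mathfrak q}$ is infinite.* Then it has two parallel mirrors, and by (Ht) all its mirrors are parallel. An orbit is a chain in which consecutive elements form edges with labels in $\mathfrak q$.

A nonzero submodule contains a singular vector, of some degree $\mu$ in the orbit of $\lambda$. By Lemma 6.3, this vector is unique up to a scalar. So it is a multiple of the composite along the chain, on which $\mathbb V$ is nonzero. This proves $(*)$.

Propositions 4.3 and 5.5 now give the equivalence over the universal ring. Both sides commute with base change, by Sections 5.1 and 6.1. The theorem follows. ∎

## 7. Proof of Proposition 6.4: reflection

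Fix an orbit $J$, with representative $i\in\Sigma_0$. Suppose first that $\lambda-\mu=y\alpha_i$. By Lemma 6.2, there is a twisted trace over $R/\mathfrak p$ with value $1$ on $E_i^{(y)}$. This proves the proposition for such edges.

On the locus $\tau_{\lambda-y\alpha_i,\lambda}=1$, write this singular vector as $u_ym_\lambda$, normalized so that
$$u_y=\sum_{\kappa\in\Lambda'}a_{y,\kappa}K_\kappa,\qquad a_{y,0}=F_i^y.$$

### 7.1. Restriction to relative rank one

Let $A_J\subset A$ be the dual of $H_J$. Let $A^J$ consist of the functionals vanishing on $E_j^{(n)}H$ for all $j\in J$ and $n\ge1$. By the dual PBW basis, multiplication $A_J\otimes A^J\to A$ is bijective. Also, $A^J$ has finite rank in each coset of $\bigoplus_{j\in J}\mathbb Z\alpha_j$.

The subspace $A^J\mathcal S_\lambda$ is stable under $H_J$ by (3.1). So, as a module over $H_J$, $A_J$ and the $K_\kappa$, the module $V_\lambda$ is filtered by the rank one Verma modules $V^J_\eta=A_J\mathcal S_\eta$. There are finitely many factors for each coset of $\mathbb Z\alpha_i$ in $\bar\Lambda$.

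Let $\mathfrak I\subset A_J$ be the ideal spanned by the degrees outside $\mathbb N\alpha_i$. Let $\pi:V_\lambda\to V_\lambda/\mathfrak IV_\lambda$ be the projection. Its target is free over $R[F_i]$.

**Lemma 7.1.** *Over any field, $\pi$ is injective on the $H_J$-singular vectors of a given degree.*

*Proof.* The filtration splits over $A_J$. So it suffices to treat a single $V_\eta^J$, where this is Lemma 6.2(1). ∎

### 7.2. Interpolation

**Lemma 7.2.** *For $x\in R\otimes B$ there are an integer $N$ and a Laurent polynomial $P_x$ with coefficients in $V_\lambda/\mathfrak IV_\lambda$ such that, for all $y\ge N$,*
$$\pi(xu_ym_\lambda)=F_i^{\,y-N}P_x(v^y)\qquad\text{on the locus }\tau_{\lambda-y\alpha_i,\lambda}=1.$$

*Proof. Step I: commuting past $A_J$.* The algebra $A_J$ acts on the target through $R[F_i]$. Commuting a fixed $K_{\kappa'}$ past $a_{y,\kappa}$ produces a monomial in $v$ and $v^y$. So we may assume that $x\in A^J$ is homogeneous.

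Over $\mathbb Q(v)$, Lusztig's symmetric form gives an isomorphism $\iota:A\to H$ with $\iota(F_j)=\tilde E_j:=(v_j-v_j^{-1})E_j$. It satisfies $a(\iota a')=a'(\iota a)$. The right adjoint action of $A$ on itself satisfies
$$x\triangleleft F_j=xF_j-v^{(|x|,\alpha_j)}F_jx,\qquad xa=\sum v^{(|x|,|a_{(1)}|)}a_{(1)}(x\triangleleft a_{(2)}).$$
The action of $A_J$ preserves $A^J$.

We also have $A\triangleleft\iota^{-1}(H)\subset A$. Indeed, by the Leibniz rule, the operators
$$a\mapsto a(-\cdot E_j),\qquad a\mapsto v^{-(|a|,\alpha_j)}\,a\triangleleft\iota^{-1}(E_j)$$
make $A$ the dual of the ordinary Verma module of highest weight $0$. Its integral form is stable under divided powers.

Let $b$ run over a homogeneous basis of $H_J$, with dual basis $b^*$. Put $x_b=x\triangleleft\iota^{-1}(b)\in A^J$. Only finitely many $x_b$ are nonzero. Since $F_i^n(E_i^{(n)})=v_i^{n(n-1)/2}$, we obtain for $a\in A_J$
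$$xa\equiv\sum_{n,b}v^{n(|x|,\alpha_i)}\,v_i^{-n(n-1)/2}\,a\big(E_i^{(n)}\iota(b^*)\big)\,F_i^nx_b\pmod{\mathfrak IA}.\tag{7.1}$$

*Step II: values of the trace.* Let $w\in\iota(A_J)$ have total degree $m$. We claim that in $C_y$ the element $E_i^{(y-m)}w$ equals $E_i^{(y)}$ times an integral Laurent polynomial in $v$, $v^y$ and the $\zeta(\alpha_j)$. This polynomial is independent of $y$.

In type I, the algebra $\iota(A_J)$ is generated by the $\tilde E_j$. Rotate each of them into $\tilde E_i$, and use
$$\tilde E_iE_i^{(n-1)}=(v_i^n-v_i^{-n})E_i^{(n)}.\tag{7.2}$$

In type II let $i=1$. The dual PBW basis shows that $\iota(A_J)$ is spanned by the monomials $\tilde E_1^a\tilde X^b\tilde E_2^c$, where $\tilde X=(v-v^{-1})X$. Rotating $\tilde E_2^c$ and using (7.2), we reduce to $a=c=0$. We then lower $b$ by the identity
$$E_1^{(n)}\tilde X=v^{-n}E_1^{(n+1)}\tilde E_2-v\tilde E_2E_1^{(n+1)}.$$
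In the second term, rotate the initial $\tilde E_2$ to the end, where it becomes $\tilde E_1$. Since $\tilde X$ commutes with the $\tilde E_j$ up to powers of $v$, the claim follows by induction on $b$.

*Step III: conclusion.* Apply (7.1) to $a=a_{y,\kappa}$. A term with $b$ of total degree $m$ has $n=y-m$, and $\kappa$ is determined by $b$.

For the trace attached to $u_y$, the $\zeta(\alpha_j)$ are monomials in $z$, $v$ and $v^y$. The rescaling in the proof of Lemma 6.1 does not depend on $y$. So by Step II,
$$a_{y,\kappa}\big(E_i^{(y-m)}\iota(b^*)\big)=v_i^{y(y-1)/2}\cdot(\text{a Laurent polynomial in }v^y\text{ over }R).$$
The terms quadratic in $y$ cancel in the exponents of (7.1). This proves the lemma. ∎

### 7.3. The induction

Let $\lambda-\mu=n\alpha$. We have $\mathfrak p=(\tau_{\mu\lambda}-\epsilon)$ with $\epsilon=\pm1$, and $R/\mathfrak p$ is a Laurent polynomial ring over $\mathbb Z$. We use induction on $h(\alpha)$, the simple roots having been treated.

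Choose $J$ with $s_J(n\alpha)=n\alpha-l\alpha_i$ and $l>0$. Put
$$\lambda_y=\lambda-y\alpha_i,\qquad\mu_y=\mu-(y-l)\alpha_i.$$
Then $(\mu_y,\lambda_y)$ is an edge with root $s_J(\alpha,\gamma)$. Let $b=(\alpha_i,\gamma_J)$, and write $s_J\gamma=\gamma-k\gamma_J$. For $y>l$, formula (2.1) gives
$$\tau_{\mu_y\mu}=\tau_{\lambda_y\lambda}=z(\gamma_J)v^{2(\lambda+\rho,\gamma_J)-by},\qquad\tau_{\mu_y\lambda_y}=\tau_{\mu\lambda}\,\tau_{\lambda_y\lambda}^{-k}.\tag{7.3}$$

The vectors $\gamma$ and $\gamma_J$ are linearly independent. So, by extracting roots of monomials, we obtain a finite extension $S=S_0[\mathsf x_0^{\pm1}]$ of $R/\mathfrak p$ of the following form. The ring $S_0$ is a Laurent polynomial ring over cyclotomic integers, with a variable $v_0$. For some $M$,
$$v=v_0^M,\qquad z(\gamma_J)v^{2(\lambda+\rho,\gamma_J)}=\mathsf x^b,\qquad\text{where }\mathsf x=\mathsf x_0^M.$$
Let $S_y=S/(\mathsf x_0-v_0^y)$, with fraction field $k_y$.

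For $y\gg0$, the terms of a given Laurent polynomial remain distinct in $S_y$. So an element of $S$ is zero, or a unit, if its image in $S_y$ is so for all $y\gg0$.

*Step I: large integers $y$.* By (7.3) and induction, over $S_y$ there is a singular vector $x_ym_{\lambda_y}$ of degree $\mu_y$ on which $\mathbb V$ is a unit.

We may choose $x_y$ to be a Laurent polynomial in $v^y$ with coefficients in $R\otimes B$. Indeed, subtract $\eta$ from all degrees of a weight module, and rescale $E_j$ by $v^{(\eta,\alpha_j)}$ and $K_\kappa$ by $v^{(\eta,\kappa)}$. The result is a weight module for the parameter $zv^{2(\eta,-)}$. So all the $x_y$ are obtained by translating $x_0$.

The composite $V_{\mu_y}\to V_{\lambda_y}\to V_\lambda$ is given by the singular vector $x_yu_ym_\lambda$. We show that, over $k_y$ with $y\gg0$, it factors through $V_\mu$.

Consider the finitely many factors $V_\eta^J$ of $V_\lambda$ with $\eta\in\mu+\mathbb Z\alpha_i$. As in Section 6.4, the $\mathrm{Ext}^1$ groups between them are torsion over $\mathbb Z[v^{\pm1},z(\gamma_J)^{\pm1}]$. So their filtration splits over $k_y$ for $y\gg0$.

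By Lemma 6.2(1), an $H_J$-singular vector of degree $\mu_y$ has a nonzero component in $V_\eta^J$ only if $\tau_{\mu_y\eta}=v^{(\eta-\mu,\gamma_J)}$ is a root of unity. This forces $\eta=\mu$. By the same lemma,
$$x_yu_ym_\lambda=u'_{y-l}\,m_y\tag{7.4}$$
for an $H_J$-singular vector $m_y$ of degree $\mu$. Here $u'$ is defined as $u$, with $\mu$ in place of $\lambda$.

For $j\notin J$, the element $E_j$ commutes with $A_J$ and skew-commutes with the $K_\kappa$. So $E_ju'_{y-l}=u''E_j$ for some nonzero $u''\in B\otimes k_y$. Since this ring is a domain, $E_jm_y=0$. As $v$ is transcendental in $k_y$, the vector $m_y$ is singular. By (7.4), $\mathbb V(m_y)$ is a unit of $S_y$.

*Step II: interpolation in $y$.* Apply $\pi$ to (7.4). The right side becomes $F_i^{y-l}\pi(m_y)$. By Lemma 7.2, there are a fixed $N\ge l$ and a Laurent polynomial $P$ such that
$$F_i^{N-l}\pi(m_y)=P(v^y)\qquad(y\gg0).$$
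On the degree $\mu$ part of $V_\lambda\otimes S$, consider the linear map
$$\Psi:m\mapsto\big(F_i^{N-l}\pi(m),\ (E_j^{(a)}m)_{j\in\Sigma,\,a\ge1}\big).$$
By Lemma 7.1, it is injective on every fiber. So it is split injective, with projective cokernel.

The element $(P(\mathsf x),0)$ lies in the image of $\Psi$ over $k_y$ for all $y\gg0$. Therefore it equals $\Psi(m)$ for some $m$ defined over $S$. This vector is singular and specializes to $m_y$. Hence $\mathbb V(m)$ is a unit of $S$, and we rescale it to be $1$.

By Lemma 6.3, such a normalized singular vector is unique over any extension of $\operatorname{Frac}(R/\mathfrak p)$. So it is defined over that field. Since it is also integral, it is defined over $R/\mathfrak p$. This proves Proposition 6.4 and completes the proof of Theorem 3.3. ∎
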